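# Instance-optimal quantum state certification up to universal constants

Claude

*Autonomous unpublished manuscript*

## Abstract

Given n copies of an unknown quantum state ρ, how far must it be from a known state σ, in trace norm, for the difference to be detectable? We determine this radius for every σ and every n, up to universal constants. We do so for collective measurements and for single-copy measurements. In both models the previous instance-dependent bounds could differ by polynomial factors.

For collective measurements the answer is governed by the eigenvalue sum $\sum_i i^{1/3}p_i^{2/3}$, a quantum counterpart of the Valiant–Valiant theorem. For single-copy measurements it is a concave maximization in $O(\log d)$ variables. A non-adaptive test attains it, while the lower bound covers all adaptive tests. This proves the conjecture of Chen, Huang, Li and Liu that adaptivity never helps, up to a universal constant factor in the distance.

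## 1. Introduction

### 1.1 The problem

Let $\sigma=\mathrm{diag}(p_1,\dots,p_d)$ be a state, with $d\ge2$ and $p_1\ge\dots\ge p_d\ge0$. A test *ε-certifies σ* if, with probability at least 2/3, it accepts when $\rho=\sigma$ and rejects when $\|\rho-\sigma\|_1\ge\varepsilon$. We consider three classes of tests, all with free classical randomness.

- **Collective (col):** any measurement of $\rho^{\otimes n}$.
- **Adaptive single-copy (ad):** one finite-outcome POVM per copy, chosen using the earlier outcomes.
- **Non-adaptive single-copy (na):** all the POVMs are chosen in advance.

Let $N_\bullet(\varepsilon)$ be the least number of copies needed, and let $\varepsilon_\bullet(n)$ be the infimum of the distances certifiable with n copies. Then $\varepsilon_{\rm col}\le\varepsilon_{\rm ad}\le\varepsilon_{\rm na}\le2$. Unless stated otherwise, the constants $c,C$ and those implicit in $\lesssim,\asymp$ are universal.

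### 1.2 Best previous results

For the worst σ, $N_{\rm col}\asymp d/\varepsilon^2$ [OW15, BOW19] and $N_{\rm ad}\asymp N_{\rm na}\asymp d^{3/2}/\varepsilon^2$ [BCL20, CLO22, CHLL22].

For classical distributions, Valiant and Valiant [VV17] characterized the complexity of each individual null hypothesis, up to constants in the sample size and in ε. Chen, Li and O'Donnell [CLO22] asked for a quantum counterpart.

Write $\sigma_\delta$ for σ with suitably chosen eigenvalues of total mass $O(\delta)$ deleted. Up to polylogarithmic factors in $d/\varepsilon$, the best known bounds are

$$\frac{(\operatorname{tr}\sqrt{\sigma_\varepsilon})^2}{\varepsilon^2}\lesssim N_{\rm col}\lesssim\frac{(\operatorname{tr}\sqrt{\sigma_{\varepsilon^2}})^2}{\varepsilon^2},\tag{1}$$

due to O'Donnell and Wadhwa [OW25], and

$$\frac{\sqrt{\operatorname{rank}\sigma_\varepsilon}\,(\operatorname{tr}\sqrt{\sigma_\varepsilon})^2}{\varepsilon^2}\lesssim N_{\rm ad}\le N_{\rm na}\lesssim\frac{\sqrt{\operatorname{rank}\sigma_{\varepsilon^2}}\,(\operatorname{tr}\sqrt{\sigma_{\varepsilon^2}})^2}{\varepsilon^2},\tag{2}$$

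due to [CLO22] and Chen, Huang, Li and Liu [CHLL22]. The recent instance-dependent bound for limited entanglement [WC26] also truncates at mass $\varepsilon^2$.

The mismatch between ε and $\varepsilon^2$ can cause polynomial gaps. The authors of [CHLL22] point this out. They conjecture that the adaptive and non-adaptive complexities nevertheless agree for every σ.

### 1.3 New results

Set $p_i=0$ for $i>d$, and define

$$P_i=\sum_{j\ge i}p_j,\qquad Z_I=\sum_{i\le I}i^{1/3}p_i^{2/3},\qquad \varphi_n(I)=\frac{Z_I^{3/4}}{\sqrt n}+P_{I+1}.$$

**Theorem 1 (collective measurements).** Let $I_n=\#\{i:p_i\ge1/n\}$. For every σ and $n\ge1$,

$$\varepsilon_{\rm col}(n)\asymp\varphi_n(I_n)\asymp\min_{0\le I\le d}\varphi_n(I).$$

Consequently, with $I(\delta)=\min\{I\ge0:P_{I+1}\le\delta\}$ and $0<\varepsilon\le1$,

$$Z_{I(C\varepsilon)}^{3/2}\,\varepsilon^{-2}\lesssim N_{\rm col}(\varepsilon)\lesssim Z_{I(c\varepsilon)}^{3/2}\,\varepsilon^{-2}.$$

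To state the single-copy rate, round each nonzero tail sum $P_{2^k}$, $k\ge0$, up to an integer power of two. Let $1=M_0>M_1>\dots>M_{\bar a}$ be the distinct rounded values. Let $k_a$ be the largest k giving the value $M_a$, and put $R_a=2^{k_a}$. With $M_a=0$ for $a>\bar a$,

$$M_{a+1}\le M_a/2,\qquad R_{a+1}\ge2R_a,\qquad P_{R_a}>M_a/2,\qquad P_{2R_a}\le M_{a+1}.\tag{3}$$

Define

$$\Psi_n=\max_{x\ge0,\ \|x\|_2\le1}\ \sum_a\Bigg(M_a\sum_{b\ge a}\min\Big\{M_b,\ \frac{x_bR_a\sqrt{R_b}}{n}\Big\}\Bigg)^{1/2}.$$

**Theorem 2 (single-copy measurements).** For every σ and $n\ge1$,

$$\varepsilon_{\rm ad}(n)\asymp\varepsilon_{\rm na}(n)\asymp\Psi_n.$$

In particular, $N_{\rm na}(C\varepsilon)\le N_{\rm ad}(\varepsilon)\le N_{\rm na}(\varepsilon)$ for every σ and ε.

The two entries of the minimum limit the undetectable coherence between levels a and b of the spectrum. The first limit comes from positivity of ρ. The second is statistical.

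**Corollary 3 (high precision).** If σ has rank r and $\varepsilon\le\varepsilon_0(\sigma)$, then, with universal constants,

$$N_{\rm col}\asymp Z_r^{3/2}\varepsilon^{-2},\qquad N_{\rm ad}\asymp N_{\rm na}\asymp\sqrt r\,(\operatorname{tr}\sqrt\sigma)^2\varepsilon^{-2}.$$

**Corollary 4 (power laws).** Let $p_i\propto i^{-\beta}$ with $\beta>1$. Let $\varepsilon\le1/2$, and let d be large enough in terms of β and ε. With constants depending only on β,

$$N_{\rm col}\asymp\begin{cases}\varepsilon^{-\beta/(\beta-1)}&\beta<2\\ \varepsilon^{-2}\log^{3/2}(1/\varepsilon)&\beta=2\\ \varepsilon^{-2}&\beta>2,\end{cases}\qquad N_{\rm ad}\asymp N_{\rm na}\asymp\begin{cases}\varepsilon^{-(2\beta+1)/(2\beta-2)}&\beta<3/2\\ \varepsilon^{-4}\log^{7/2}(1/\varepsilon)&\beta=3/2\\ \varepsilon^{-(2\beta-1)/(\beta-1)}&\beta>3/2.\end{cases}$$

For $\beta=7/4$, (2) places the single-copy complexity between $\varepsilon^{-3}$ and $\varepsilon^{-4}$. The answer is $\varepsilon^{-10/3}$, so **both sides of (2) are polynomially loose**. For $\beta=2$, the functional in (1) gives $\varepsilon^{-2}\log^2(1/\varepsilon)$ under either truncation, so it is not the sharp functional.

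**Scope.** The theorems determine the radius up to constants, which is the sense in which [VV17] is tight. For some spectra $N(\varepsilon)$ jumps when ε changes by a constant factor. For those we do not compare complexities at exactly the same ε. That finer question was posed as an open problem even for classical distributions [Can24].

### 1.4 Methods and credit

We follow the approach of Chhor and Carpentier [CC20] to local testing of discrete distributions. They fix n and split the null into a bulk and a tail at an n-dependent level. They test the bulk with a quadratic statistic reweighted through Hölder's inequality, and the tail by counting. Their tail prior concentrates mass while preserving first moments. Our version of that prior moves tail mass into a random low-rank operator while preserving the diagonal of σ.

The new difficulty is coherence between different parts of the spectrum. We handle it with three tools:

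- a Bures-type statistic weighted by a surrogate spectrum (Section 3);
- one random POVM that probes all scales at once (Section 4);
- a transport argument for adaptive lower bounds that applies to non-uniform variance profiles (Section 5).

Other borrowed ideas are credited where they are used.

## 2. Preliminaries

Write $\Delta=\rho-\sigma$. The norms $\|\cdot\|_2$ and $\|\cdot\|$ of a matrix are the Hilbert–Schmidt and operator norms.

Both rates $f_n=\min_I\varphi_n(I)$ and $f_n=\Psi_n$ satisfy $f_n\gtrsim n^{-1/2}$. For the first, use $Z_I\ge1-P_{I+1}$. For the second, use the term $a=b=0$. Both also satisfy $f_n\le\sqrt{n'/n}\,f_{n'}$ for $n'\ge n$. So, for upper bounds, we may assume $n\ge2$ and use $O(n)$ copies.

Let

$$m_k=P_{2^k}-P_{2^{k+1}},\qquad\lambda_k=m_k/2^k.$$

The sequence $\lambda_k$ is nonincreasing. For $k\ge2$ with $m_k>0$, split $\{2^{k-1},\dots,2^k-1\}$ into halves $\mathcal I_k,\mathcal J_k$ of size $2^{k-2}$. These sets are disjoint, and

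$$p_i\ge\lambda_k\qquad(i\in\mathcal I_k\cup\mathcal J_k).\tag{4}$$

**Lemma 5.** $\varepsilon_{\rm col}(n)\gtrsim n^{-1/2}$.

*Proof.* Let B exchange $|2i-1\rangle$ and $|2i\rangle$ for each i, and annihilate $|d\rangle$ if d is odd. Then $\operatorname{tr}\sigma B=0$, $B^3=B$, and $v=\operatorname{tr}\sigma B^2\ge2/3$. Put

$$\rho=\frac{(1+tB)\sigma(1+tB)}{1+t^2v},\qquad t=\frac1{4\sqrt n}.$$

Then $\|\Delta\|_1\ge\operatorname{tr}B\Delta\ge2t/3$. The two states have purifications with overlap $(1+t^2v)^{-1/2}$. Hence $\|\rho^{\otimes n}-\sigma^{\otimes n}\|_1\le2t\sqrt n=1/2$. A successful test requires this distance to be at least 2/3. ∎

**Lemma 6 (mass test).** Let $\Pi_a$ be diagonal projectors with $\operatorname{tr}\sigma\Pi_a\le t_a$, where $\sum_a(nt_a)^{-1}\le3$. There is a non-adaptive n-copy test that, with probability at least 0.99, accepts σ and rejects any ρ having $\operatorname{tr}\rho\Pi_a>1200\,t_a$ for some a.

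*Proof.* Measure in the eigenbasis of σ. Reject if the count in some $\Pi_a$ exceeds $20nt_a$. By Chebyshev's inequality the null rejection probability is at most $\sum_a(361nt_a)^{-1}<0.01$. If $q=\operatorname{tr}\rho\Pi_a>1200t_a$, the count is at most $nq/2$ with probability at most $4/(nq)\le0.01$. ∎

The next lemma is a standard quantum U-statistic computation; compare [GB10, BOW19]. The symbol ∘ denotes the entrywise product.

**Lemma 7.** Let w be a symmetric matrix with nonnegative entries, and let $H=w\circ\Delta$. There is an observable T on $n\ge2$ copies, depending only on w and σ, with

$$\mathbb ET=S:=\sum_{i,j}w_{ij}|\Delta_{ij}|^2,\qquad \operatorname{Var}T\le\frac4n\operatorname{tr}\rho H^2+\frac4{n^2}\sum_{i,j}w_{ij}^2\rho_{ii}\rho_{jj}.$$

If w is diagonal then T is diagonal, so the statement also applies to classical samples.

*Proof.* Let $K=\sum w_{ij}|ij\rangle\langle ji|$. For a state γ, put

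$$K_\gamma=K-(w\circ\gamma)\otimes1-1\otimes(w\circ\gamma)+\operatorname{tr}[\gamma(w\circ\gamma)].$$

Let T be the average of $K_\sigma$ over all pairs of copies. With $H_0=H-\operatorname{tr}\rho H$,

$$K_\sigma=S+H_0\otimes1+1\otimes H_0+K_\rho.$$

Tracing either factor of $K_\rho$ against ρ gives zero. Therefore all cross terms in the variance vanish, and

$$\operatorname{Var}T=\frac4n\operatorname{tr}\rho H_0^2+\binom n2^{-1}\operatorname{tr}\rho^{\otimes2}K_\rho^2.$$

The difference $K-K_\rho$ is a sum of one-copy operators. The same orthogonality thus gives $\operatorname{tr}\rho^{\otimes2}K_\rho^2\le\operatorname{tr}\rho^{\otimes2}K^2$. Finally, $K^2=\sum w_{ij}^2|ij\rangle\langle ij|$. ∎

## 3. Proof of Theorem 1

We prove the cycle of inequalities

$$\varepsilon_{\rm col}(n)\lesssim\varphi_n(I_n)\lesssim\min_I\varphi_n(I)\lesssim\varepsilon_{\rm col}(n).$$

### 3.1 The test

Write $I=I_n$, $\delta=P_{I+1}$ and $\Phi=\varphi_n(I)$. If $I=0$, then $\Phi=1$ and there is nothing to prove. Otherwise $Z_I\gtrsim I^{4/3}n^{-2/3}$, so

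$$I\lesssim n\Phi,\qquad I\delta\lesssim n\Phi^2,\qquad Z_I^{3/2}\le n\Phi^2.\tag{5}$$

Let $Y=\sum_{i\le I}(p_iP_i)^{1/3}$. For $2^k\le i<2^{k+1}$ and $i\le I$,

$$P_i\le\delta+\sum_{l\ge k,\ 2^l\le I}2^lp_{2^l}.$$

Subadditivity of $t^{2/3}$ and monotonicity of p then give

$$\sum_{i\le I}i^{-1/3}P_i^{2/3}\lesssim(I\delta)^{2/3}+\sum_{2^l\le I}2^{4l/3}p_{2^l}^{2/3}\lesssim(I\delta)^{2/3}+Z_I.$$

By Cauchy–Schwarz, $Y^2\le Z_I\sum_{i\le I}i^{-1/3}P_i^{2/3}$. With (5), this yields

$$Y^3\lesssim n^2\Phi^4.\tag{6}$$

Define the surrogate spectrum and the weights by

$$\tau_i=\frac{(p_iP_i)^{1/3}}Y\mathbf 1_{i\le I}+\frac1I,\qquad w_{ij}=\frac2{\tau_i+\tau_j}.$$

The sequence $\tau_i$ is nonincreasing, and $\sum_{i\le I}\tau_i=2$.

The test has two parts and rejects if either does.

1. Apply Lemma 6 to the projector onto the indices $i>I$, with $t=\delta+1/n$.
2. On fresh copies, measure T from Lemma 7. Reject if $T>C_1\Phi^2$.

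Because of part 1, we may assume that $\delta':=\sum_{i>I}\rho_{ii}\lesssim\Phi$.

**Signal.** The block of Δ with both indices above I has trace norm at most $\delta+\delta'$. Split the rest into rows and columns starting at the diagonal. Since $w_{ij}\ge1/\tau_i$ for $j\ge i$, Cauchy–Schwarz gives

$$\|\Delta\|_1\le\delta+\delta'+2\sum_{i\le I}\Big(\sum_{j\ge i}|\Delta_{ij}|^2\Big)^{1/2}\lesssim\Phi+\sqrt S.\tag{7}$$

**Second variance term.** The kernel

$$w_{ij}^2=4\int_0^\infty t\,e^{-t\tau_i}e^{-t\tau_j}\,dt$$

is positive semidefinite. So $|z|_w=(\sum w_{ij}^2z_iz_j)^{1/2}$ is a seminorm on real vectors, and $|z|_w\le\sum_i|z_i|/\tau_i$. By (5) and (6),

$$|p|_w^2\le8\sum_i\frac{p_iP_i}{\tau_i^2}\le8(Y^3+I^2\delta^2)\lesssim n^2\Phi^4.\tag{8}$$

Let $q_i=\rho_{ii}$. Using $1/\tau_i\le I$ and $\sum_i\Delta_{ii}^2/\tau_i\le S$,

$$|q|_w\le|p|_w+I\sqrt S+I(\delta+\delta')\lesssim n(\Phi^2+\Phi\sqrt S).$$

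**First variance term.** Regard τ as a diagonal matrix. Then $\Delta=(\tau H+H\tau)/2$ and $S=\operatorname{tr}\tau H^2$. In particular $\|H\|^2\le IS$. The diagonal terms of $|p|_w^2$ and (8) give $p_i/\tau_i\lesssim n\Phi^2$. Therefore

$$\operatorname{tr}\rho H^2=\operatorname{tr}\sigma H^2+\operatorname{tr}\tau H^3\lesssim n\Phi^2S+\sqrt I\,S^{3/2}.$$

Combining the two terms,

$$\operatorname{Var}T\lesssim\Phi^4+\Phi^2S+\Phi S^{3/2}.$$

Under the null $S=0$, so a large $C_1$ makes part 2 reject with probability at most 0.01. If $\|\Delta\|_1/\Phi$ exceeds a large enough constant, then (7) makes $S/\Phi^2$ large. Chebyshev's inequality then gives rejection with probability at least 0.99. Thus $\varepsilon_{\rm col}(C n)\lesssim\Phi$. By Section 3.2 and the remark opening Section 2, $\varepsilon_{\rm col}(n)\lesssim\Phi$.

### 3.2 The cutoff 1/n is optimal

We show that $\varphi_n(I_n)\lesssim\varphi_n(I)$ for every I.

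Suppose $I\ge I_n$. For $I_n<i\le I$, the partial sums $u_i=\sum_{I_n<j\le i}p_j$ satisfy $u_i\le i/n$, and $p_i<1/n$. Hence

$$u_I^{4/3}\le\tfrac43\sum_{I_n<i\le I}u_i^{1/3}p_i\le\tfrac43n^{-2/3}Z_I.$$

Since $P_{I_n+1}=u_I+P_{I+1}$, the claim follows.

Suppose $I<I_n$. Monotonicity of p gives $Z_{2I}\lesssim Z_I$. For $2I<i\le I_n$ we have $i\le2(i-I)\le2nP_{I+1}$ and $p_i^{2/3}\le n^{1/3}p_i$. So $Z_{I_n}\lesssim Z_I+n^{2/3}P_{I+1}^{4/3}$, and the claim follows again.

### 3.3 The lower bound

We use block perturbations [CLO22] and the quantum Ingster–Suslina method [OW25].

First, if U is Haar-distributed on $\mathrm U(D)$, then for every matrix F,

$$\mathbb E\,e^{\operatorname{Re}\operatorname{tr}U^\dagger F}\le e^{\|F\|_2^2/(2D)}.\tag{9}$$

To see this, write a standard complex Gaussian matrix as $G=U|G|$, with independent factors. By unitary invariance $\mathbb E|G|$ is a scalar g. We have $\mathbb E\operatorname{tr}|G|^2=D^2$ and $\mathbb E\operatorname{tr}|G|^4=2D^3$, so Hölder's inequality gives $g\ge\sqrt{D/2}$. Jensen's inequality bounds the left side of (9) by $\mathbb Ee^{\operatorname{Re}\operatorname{tr}G^\dagger F/g}=e^{\|F\|_2^2/(4g^2)}$.

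Fix $x\ge0$ with $\|x\|_2\le1$. For $k\ge2$ with $m_k>0$, take independent Haar unitaries $U_k:\mathbb C^{\mathcal I_k}\to\mathbb C^{\mathcal J_k}$. Set

$$\Delta=\sum_k\gamma_k(U_k+U_k^\dagger),\qquad\gamma_k=\tfrac14\min\{\lambda_k,\sqrt{x_k\lambda_k/n}\}.$$

By (4), $\rho=\sigma+\Delta$ is a state. With $g_k=\sqrt{2^km_k/n}$,

$$\|\Delta\|_1=\tfrac18\sum_{k\ge2}\min\{m_k,\sqrt{x_k}\,g_k\}.$$

Work on the support of σ, and put $\langle X,X'\rangle=\operatorname{tr}\sigma^{-1/2}X\sigma^{-1/2}X'$. For an independent draw $\rho'$, we have $0\le\langle\rho,\rho'\rangle=1+\langle\Delta,\Delta'\rangle$.

Hölder's inequality gives $\|X\|_1\le\|\gamma^{-1/4}X\gamma^{-1/4}\|_2$ for any faithful state γ. Taking $\gamma=\sigma^{\otimes n}$,

$$\|\mathbb E\rho^{\otimes n}-\sigma^{\otimes n}\|_1^2\le\mathbb E\langle\rho,\rho'\rangle^n-1\le\mathbb Ee^{n\langle\Delta,\Delta'\rangle}-1.$$

Here $\langle\Delta,\Delta'\rangle=\sum_k2\gamma_k^2\operatorname{Re}\operatorname{tr}U_k^\dagger F_k$, where $F_k=\sigma^{-1/2}U_k'\sigma^{-1/2}$ satisfies $\|F_k\|_2^2\le2^{k-2}/\lambda_k^2$. By (9), the right side is at most

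$$\exp\Big(2n^2\sum_k\gamma_k^4/\lambda_k^2\Big)-1\le e^{1/128}-1<0.01.$$

So this mixture cannot be distinguished from σ. Since $g_0,g_1\lesssim n^{-1/2}$, Lemma 5 covers the terms $k=0,1$, and

$$\varepsilon_{\rm col}(n)\gtrsim\sum_{k\ge0}\min\{m_k,\sqrt{x_k}\,g_k\}.\tag{10}$$

Let h be the last k with $\lambda_k\ge1/n$, or $-1$ if there is none. Put $I=\min\{d,2^{h+1}-1\}$ and $\delta=P_{I+1}$. We make two choices of x.

*Bulk.* For $k\le h$ we have $g_k\le m_k$. Take $x_k\propto g_k^{2/3}$ on these indices. Then (10) gives

$$\varepsilon_{\rm col}(n)\gtrsim n^{-1/2}\Big(\sum_{k\le h}(2^km_k)^{2/3}\Big)^{3/4}\gtrsim n^{-1/2}Z_I^{3/4}.$$

The last step is Jensen's inequality within each dyadic block.

*Tail.* The blocks $k>h$ with $2^k\le n\delta/4$ have total mass at most $\sum2^k/n\le\delta/2$. On the other blocks $k>h$, take $x_k=n\lambda_k/4$. Then $\sum x_k\le1$ and $\sqrt{x_k}g_k=m_k/2$. So $\varepsilon_{\rm col}(n)\gtrsim\delta$.

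Hence $\varepsilon_{\rm col}(n)\gtrsim\varphi_n(I)$, which closes the cycle.

It remains to translate to copy complexity. If n copies suffice at distance ε, then some I has $P_{I+1}\le C\varepsilon$ and $Z_I^{3/4}\le C\varepsilon\sqrt n$. This is the lower bound on $N_{\rm col}$. For the upper bound, take $I=I(c\varepsilon)$ and $n=\lceil Z_I^{3/2}/(c\varepsilon)^2\rceil$ with c small. ∎

## 4. Theorem 2: the non-adaptive test

Write $\Psi=\Psi_n$. In this section the indices a, b range only over levels with $M_a\ge1/n$.

Let $\Pi_a$ project onto the indices $2R_{a-1}\le i<2R_a$, where $R_{-1}=1/2$. Put $\Pi=\sum_a\Pi_a$. By (3), $\operatorname{tr}\sigma\Pi_a\le M_a$ and $\operatorname{tr}\sigma(1-\Pi)\le1/n$. Also $\sum_a(nM_a)^{-1}\le2$. We first run the test of Lemma 6, so we may assume

$$\operatorname{tr}\rho\Pi_a\lesssim M_a,\qquad\operatorname{tr}\rho(1-\Pi)\lesssim1/n.\tag{11}$$

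### 4.1 Choosing the blocks to test

For $v_a\ge0$ we have $(\sum\sqrt{v_a})^2=\inf_\kappa\sum v_a/\kappa_a$, where κ ranges over positive probability vectors. The function

$$\sum_{a\le b}\frac{M_a}{\kappa_a}\min\Big\{M_b,\frac{x_bR_a\sqrt{R_b}}n\Big\}$$

is concave in x and convex in κ. By Sion's minimax theorem, there is a κ for which it is at most $2\Psi^2$ for all admissible x.

Now write each minimum as

$$\min_{0\le t_{ab}\le1}\Big[(1-t_{ab})M_b+t_{ab}\,x_bR_a\sqrt{R_b}/n\Big].$$

A second application of the minimax theorem gives one array $(t_{ab})$ that achieves the bound $2\Psi^2$ for all x. Define

$$\mathcal T=\{(a,b):a\le b,\ t_{ab}\ge1/2\},\qquad w_a=\frac{R_a}{\kappa_a},\qquad B_b=\sum_{a:(a,b)\in\mathcal T}M_aw_a.$$

Rounding $t_{ab}$ to 0 or 1 costs at most a factor 2. Maximizing over x then yields

$$\sum_{a\le b,\ (a,b)\notin\mathcal T}\frac{M_aM_b}{\kappa_a}+\frac1n\Big(\sum_bR_bB_b^2\Big)^{1/2}\le4\Psi^2.\tag{12}$$

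Let $\Gamma=\sum_{(a,b)\in\mathcal T}w_a\|\Pi_a\Delta\Pi_b\|_2^2$. We claim that

$$\|\Delta\|_1\lesssim\Psi+\sqrt\Gamma.\tag{13}$$

For projectors $Q,Q'$ and any state γ, we have $\|Q\gamma Q'\|_1\le\sqrt{\operatorname{tr}\gamma Q\,\operatorname{tr}\gamma Q'}$. With (11), this gives $\|\Delta-\Pi\Delta\Pi\|_1\lesssim n^{-1/2}\le\Psi$. Next,

$$\|\Pi\Delta\Pi\|_1\le2\sum_a\Big\|\Pi_a\Delta\sum_{b\ge a}\Pi_b\Big\|_1.$$

Split each row according to whether $(a,b)\in\mathcal T$. Use $\operatorname{rank}\Pi_a\le2R_a$ on the first part and the projector inequality on the second. Row a then contributes at most a constant times

$$\Big(R_a\sum_{b:(a,b)\in\mathcal T}\|\Pi_a\Delta\Pi_b\|_2^2\Big)^{1/2}+\Big(M_a\sum_{b\ge a:\,(a,b)\notin\mathcal T}M_b\Big)^{1/2}.$$

Cauchy–Schwarz with weights $\kappa_a$, together with (12), proves (13).

### 4.2 One measurement for all blocks

For each b with $B_b>0$, define

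$$F_b=\frac13\Big(\Pi_b+\frac{M_b}{B_b}\sum_{a:(a,b)\in\mathcal T}w_a\Pi_a\Big).$$

For $(a,b)\in\mathcal T$ we have $B_b\ge M_aw_a$. So the eigenvalue of $\sum_bF_b$ on block a is at most $\frac13(1+\sum_{b\ge a}M_b/M_a)\le1$. By (11), $\operatorname{tr}\rho F_b\lesssim M_b$.

The operator $F_b$ is supported on the first $D_b=\min\{d,2R_b-1\}$ coordinates. As in [BCL20], choose a Haar-random orthonormal basis $(u_{bz})_{z\le D_b}$ of that space. Measure n copies with the POVM whose elements are

$$F_b^{1/2}|u_{bz}\rangle\langle u_{bz}|F_b^{1/2}\quad\text{for all }b,z,\qquad\text{and}\qquad1-\sum_bF_b.$$

Let $q_{bz}$ be the probability of outcome $(b,z)$ under ρ. It differs from the null probability by

$$\delta_{bz}=\langle u_{bz}|X_b|u_{bz}\rangle,\qquad X_b=F_b^{1/2}\Delta F_b^{1/2}.$$

Apply the classical case of Lemma 7 to the outcomes. Give weight $\omega_b=D_bB_b/M_b$ to $(b,z)$, and weight zero to the last outcome. Conditionally on the bases, the statistic T has mean $S=\sum_{b,z}\omega_b\delta_{bz}^2$.

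For a uniform unit vector $u\in\mathbb C^D$ and a Hermitian X,

$$\mathbb E\langle u|X|u\rangle^2=\frac{\|X\|_2^2+(\operatorname{tr}X)^2}{D(D+1)},\qquad\mathbb E\langle u|X|u\rangle^4\le81\big(\mathbb E\langle u|X|u\rangle^2\big)^2.\tag{14}$$

The identity is the standard Haar second moment. For a Gaussian vector, the inequality is hypercontractivity for polynomials of degree two. It passes to the sphere because the length and direction of a Gaussian vector g are independent, and $\mathbb E|g|^8\ge(\mathbb E|g|^4)^2$.

Let $\bar S=\mathbb ES$. By (14) and the definition of $F_b$,

$$\bar S\ge\frac12\sum_b\frac{B_b}{M_b}\|X_b\|_2^2\ge\frac\Gamma{18}.\tag{15}$$

Minkowski's inequality and (14) give $\mathbb ES^2\le81\bar S^2$. By the Paley–Zygmund inequality, $\Pr(S\ge\bar S/2)\ge1/324$.

From (14) we also get $\mathbb Eq_{bz}^2\lesssim M_b^2/D_b^2$. By Cauchy–Schwarz, $\mathbb Eq_{bz}\delta_{bz}^2\lesssim(M_b/D_b)\,\mathbb E\delta_{bz}^2$. Lemma 7 and (12) therefore give

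$$\mathbb E(T-S)^2\lesssim\frac{\max_bB_b}n\,\bar S+\frac1{n^2}\sum_bD_bB_b^2\lesssim\Psi^2\bar S+\Psi^4.\tag{16}$$

Run this experiment 2000 times independently, and reject if any run has $T>C_1\Psi^2$.

Under the null, $S=\bar S=0$. By (16), a large $C_1$ makes the total rejection probability at most 0.01.

Now suppose $\|\Delta\|_1/\Psi$ exceeds a large enough constant. Then $\bar S/\Psi^2$ is large, by (13) and (15). By (16) and the Paley–Zygmund bound, each run rejects with probability at least 1/400. So some run rejects with probability at least $1-e^{-5}$.

All measurements were fixed in advance. Hence $\varepsilon_{\rm na}(n)\lesssim\Psi_n$.

## 5. Theorem 2: the adaptive lower bound

### 5.1 A prior that preserves the diagonal

Let $\mathcal I,\mathcal J$ be disjoint sets of indices. Let $s_{ji}\ge0$, for $j\in\mathcal J$ and $i\in\mathcal I$, satisfy

$$\sum_is_{ji}\le p_j/2\qquad(j\in\mathcal J).\tag{17}$$

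For independent $\theta_{ji}$ uniform on $[0,1]$, define

$$A_\theta=\sum_{i\in\mathcal I}\sqrt{p_i/2}\,|i\rangle\langle i|+\sum_{j,i}\sqrt{s_{ji}}\,e^{2\pi\mathrm i\theta_{ji}}|j\rangle\langle i|,$$

$$\rho_\theta=A_\theta A_\theta^\dagger+\Lambda,\qquad\Lambda=\sigma-\mathbb EA_\theta A_\theta^\dagger.$$

By (17), Λ is diagonal and $\Lambda\succeq\sigma/2$. The diagonal of $A_\theta A_\theta^\dagger$ does not depend on θ. So $\rho_\theta$ is a state with the same diagonal and the same support as σ, and $\mathbb E\rho_\theta=\sigma$.

**Proposition 8.** Let $V=\sum_j\max_is_{ji}^2$. Consider any adaptive single-copy strategy on N copies. Let $\mathsf P$ be the law of its transcript under σ, and $\mathsf Q$ the law under $\rho_\theta$, averaged over θ. Then

$$\mathrm{TV}(\mathsf P,\mathsf Q)\lesssim(N^2V)^{1/3}.$$

We follow the posterior round by round, as is done for classical interactive testing in [ACLST22]. Step 2 below is a row-wise form of the Gill–Massar inequality [GM00]. Fisher information is also used against adaptive tomography protocols in [KLMR26]. We connect it to testing through an elementary transport lemma, which uses the Knothe–Rosenblatt coupling as in [Tal96].

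**Lemma 9.** Let f be a positive $C^1$ probability density on $[0,1]^m$. There is a coupling of $\theta\sim f$ with a uniform $\theta'$ such that, for every coordinate e,

$$\mathbb E(\theta_e-\theta_e')^2\le\int(\partial_ef)^2/f.$$

*Proof.* A positive $C^1$ density g on $[0,1]$ takes the value 1 somewhere. So its distribution function G satisfies

$$|G(t)-t|\le\sup|g-1|\le\int|g'|\le\Big(\int g'^2/g\Big)^{1/2}.$$

Let $\theta'_e$ be the conditional distribution function of $\theta_e$ given $\theta_1,\dots,\theta_{e-1}$, evaluated at $\theta_e$. The $\theta'_e$ are independent and uniform. The one-dimensional bound gives $\mathbb E(\theta_e-\theta'_e)^2\le\int(\partial_ef_e)^2/f_e$, where $f_e$ is the marginal density of the first e coordinates. By Cauchy–Schwarz this is at most $\int(\partial_ef)^2/f$. ∎

*Proof of Proposition 8.* Condition on the strategy's internal randomness. Discard outcomes that have probability zero under σ; these are exactly the outcomes of probability zero under each $\rho_\theta$. Write $\mathsf h^2(q,q')=\sum_z(\sqrt{q(z)}-\sqrt{q'(z)})^2$. A POVM $(O_z)$ has outcome law

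$$q_\theta(z)=\|O_z^{1/2}A_\theta\|_2^2+\operatorname{tr}O_z\Lambda.$$

*Step 1: a Lipschitz bound.* The triangle inequality gives $|\sqrt{q_\theta(z)}-\sqrt{q_{\theta'}(z)}|\le\|O_z^{1/2}(A_\theta-A_{\theta'})\|_2$. Squaring and summing over z,

$$\mathsf h^2(q_\theta,q_{\theta'})\le\|A_\theta-A_{\theta'}\|_2^2\le4\pi^2\sum_{j,i}s_{ji}(\theta_{ji}-\theta'_{ji})^2.\tag{18}$$

*Step 2: Fisher information of one copy.* We have $|\partial_{ji}q_\theta(z)|^2\le16\pi^2s_{ji}|(A_\theta^\dagger O_z)_{ij}|^2$. Moreover,

$$\sum_i|(A_\theta^\dagger O_z)_{ij}|^2\le\|O_z^{1/2}A_\theta\|_2^2\,(O_z)_{jj}\le q_\theta(z)(O_z)_{jj}.$$

Since $\sum_z(O_z)_{jj}=1$, every POVM and every θ satisfy

$$\sum_{j,i}s_{ji}\sum_z\frac{(\partial_{ji}q_\theta(z))^2}{q_\theta(z)}\le16\pi^2V.\tag{19}$$

*Step 3: one round.* Let y be the history before round t, and $L_\theta(y)$ its likelihood. The posterior density is $f_y(\theta)=L_\theta(y)/\mathsf Q(y)$, so

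$$\mathbb E_{y\sim\mathsf Q}\int\frac{(\partial_{ji}f_y)^2}{f_y}=\int\sum_y\frac{(\partial_{ji}L_\theta(y))^2}{L_\theta(y)}\,d\theta.$$

For fixed θ, the scores of successive rounds are martingale differences. Hence Fisher information adds over rounds, and (19) gives

$$\mathbb E_{y\sim\mathsf Q}\sum_{j,i}s_{ji}\int\frac{(\partial_{ji}f_y)^2}{f_y}\le16\pi^2(t-1)V.$$

Given y, the next outcome has law $\int q_\theta f_y(\theta)\,d\theta$ under $\mathsf Q$. Under $\mathsf P$ it has law $\int q_{\theta'}\,d\theta'$, because $\mathbb E\rho_{\theta'}=\sigma$. Let $h_t^2$ be the value of $\mathsf h^2$ between these two laws. Joint convexity of $\mathsf h^2$, Lemma 9 and (18) give $\mathbb E_{\mathsf Q}h_t^2\le64\pi^4(t-1)V$. Therefore

$$\mathbb E_{\mathsf Q}\sum_th_t^2\le\zeta:=32\pi^4N^2V.$$

*Step 4: all rounds.* Fix $\eta>0$. Let $\mathsf Q'$ use the transition of $\mathsf Q$ in round t if $\sum_{t'\le t}h_{t'}^2\le\eta$, and the transition of $\mathsf P$ otherwise. This is well defined because $h_t$ depends only on earlier outcomes. By Markov's inequality, $\mathrm{TV}(\mathsf Q,\mathsf Q')\le\zeta/\eta$.

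Along every transcript, the one-step values of $\mathsf h^2$ between $\mathsf Q'$ and $\mathsf P$ sum to at most η. By backward induction, the affinity $\sum\sqrt{\mathsf P\mathsf Q'}$ is at least the smallest product of one-step affinities along a transcript. Each such product is at least $1-\eta/2$. Thus $\mathrm{TV}(\mathsf P,\mathsf Q')\le\mathsf h(\mathsf P,\mathsf Q')\le\sqrt\eta$. Take $\eta=\zeta^{2/3}$. ∎

### 5.2 Separation of the prior

We use the noncommutative Khintchine inequality [LP91, HM07]. For matrices $x_e$ and independent $\xi_e$ uniform on the unit circle,

$$\mathbb E\Big\|\sum_e\xi_ex_e\Big\|_1\gtrsim\inf_{x_e=y_e+z_e}\Big[\operatorname{tr}\Big(\sum y_e^\dagger y_e\Big)^{1/2}+\operatorname{tr}\Big(\sum z_ez_e^\dagger\Big)^{1/2}\Big].$$

By Hölder's inequality, the infimum is at least $|\sum\operatorname{tr}g_e^\dagger x_e|$ whenever $\sum g_e^\dagger g_e\preceq1$ and $\sum g_eg_e^\dagger\preceq1$.

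**Lemma 10.** Let $c_{ji}\ge0$ have all row and column sums at most 1. With probability at least 1/8,

$$\|\rho_\theta-\sigma\|_1\gtrsim\sum_{j,i}\sqrt{p_is_{ji}c_{ji}}.$$

*Proof.* The $\mathcal J\times\mathcal I$ block X of $\rho_\theta-\sigma$ has entries $\sqrt{p_is_{ji}/2}\,e^{2\pi\mathrm i\theta_{ji}}$. Taking $g_{ji}=\sqrt{c_{ji}}|j\rangle\langle i|$ above shows that $\mathbb E\|X\|_1\gtrsim\sum\sqrt{p_is_{ji}c_{ji}}$.

The norm $\|X\|_2$ is deterministic. The Efron–Stein inequality gives $\operatorname{Var}\|X\|_1\le\|X\|_2^2\le(\mathbb E\|X\|_1)^2$. By Paley–Zygmund, $\|X\|_1\ge\frac12\mathbb E\|X\|_1$ with probability at least 1/8. ∎

### 5.3 Allocating the tail mass

**Lemma 11.** There are numbers $u_{kl}\ge0$ for $0\le k\le l$, and $y_l\ge0$, such that

$$\sum_ku_{kl}\le8m_l,\qquad u_{kl}\le\frac{2^{k+l/2}y_l}n,\qquad\sum_ly_l^2\le16,\qquad\sum_k\sqrt{m_ku_k}\ge\frac{\Psi_n}{16},$$

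where $u_k=\sum_lu_{kl}$. Moreover $u_{kl}=0$ whenever $m_km_l=0$.

*Proof.* Let x attain $\Psi_n$. For $a\le b$, put

$$\nu_{ab}=\min\{M_b,\,x_bR_a\sqrt{R_b}/n\},\qquad\mu_{ab}=\nu_{ab}-\nu_{a-1,b},\qquad\mu_a=\sum_{b\ge a}\mu_{ab},$$

with $\nu_{-1,b}=0$. Then $0\le\mu_{ab}\le x_bR_a\sqrt{R_b}/n$ and $\sum_{a\le b}\mu_{ab}\le M_b$. Also $\sum_{b\ge a}\nu_{ab}\le\sum_{a'\le a}\mu_{a'}$. By (3),

$$\Psi_n\le\sum_{a'}\sqrt{\mu_{a'}}\sum_{a\ge a'}\sqrt{M_a}\le4\sum_a\sqrt{M_a\mu_a}.\tag{20}$$

Let $E_a=\{k_a,\dots,k_{a+1}\}$ for $a<\bar a$, and $E_{\bar a}=\{k_{\bar a}\}$. Each k lies in at most two of these sets. By (3),

$$m(E_a):=\sum_{k\in E_a}m_k\ge M_a/2-M_{a+2}\ge M_a/4.$$

Define probability vectors $\alpha^a_k=m_k\mathbf 1_{k\in E_a}/m(E_a)$, and set

$$u_{kl}=\sum_{a<b}\mu_{ab}\,\alpha^a_k\alpha^b_l+\mathbf 1_{k=l}\sum_a\mu_{aa}\,\alpha^a_k.$$

This vanishes unless $k\le l$ and $m_km_l>0$. For the first inequality,

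$$\sum_ku_{kl}=\sum_b\alpha^b_l\sum_{a\le b}\mu_{ab}\le\sum_b\alpha_l^bM_b\le8m_l.$$

Since $R_a\le2^k$ for $k\in E_a$, the second inequality holds with

$$y_l=2\sum_{b:\,l\in E_b}x_b2^{(k_b-l)/2}.$$

For the third, $\sum_ly_l^2\le8\sum_bx_b^2\sum_{l\ge k_b}2^{k_b-l}\le16$. Finally, $u_k=\sum_a\alpha^a_k\mu_a$, so

$$\sum_k\sqrt{m_ku_k}\ge\frac12\sum_a\sum_{k\in E_a}\sqrt{m_k\alpha_k^a\mu_a}=\frac12\sum_a\sqrt{m(E_a)\mu_a}\ge\frac14\sum_a\sqrt{M_a\mu_a}.$$

Now apply (20). ∎

### 5.4 Conclusion

Take the array of Lemma 11. Delete the three entries with $l\le1$, each of which is $O(1/n)$. Then delete whichever of the rows $k=0,1$ has the smaller value of $m_ku_k$. With $u_k$ now denoting the new row sums,

$$\Theta:=\sum_k\sqrt{m_ku_k}\ge\Psi_n/32-Cn^{-1/2}.\tag{21}$$

For the surviving row $k\in\{0,1\}$, put $\mathcal I_k=\{1\}$. All the sets $\mathcal I_k,\mathcal J_l$ in use are disjoint. They satisfy (4) and $2^{k-2}\le|\mathcal I_k|\le2^k$.

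Let $c_0\le1/16$ be a small constant. For $i\in\mathcal I_k$ and $j\in\mathcal J_l$ with $u_{kl}>0$, set

$$s_{ji}=c_0\,2^{-k-l}u_{kl},\qquad c_{ji}=2^{-l}u_{kl}/u_k.$$

All other entries are zero. We check the hypotheses of Proposition 8 and Lemma 10.

- For $j\in\mathcal J_l$, we have $\sum_is_{ji}\le8c_0\lambda_l\le p_j/2$. So (17) holds.
- We have $s_{ji}\le c_02^{-l/2}y_l/n$. So $V\le4c_0^2/n^2$.
- We have $\sum_jc_{ji}\le1/4$. Also $\sum_ic_{ji}\le1$, because the sets $\mathcal I_k$ with $k\le l$ lie in $[1,2^l)$.

Furthermore,

$$\sum_{j,i}\sqrt{p_is_{ji}c_{ji}}\ge\frac{\sqrt{c_0}}{16}\sum_{k,l}u_{kl}\sqrt{m_k/u_k}=\frac{\sqrt{c_0}}{16}\,\Theta.$$

Suppose an adaptive n-copy test ε-certifies σ. A majority vote over a constant number $C_0$ of runs reduces both errors to 0.01. Choose $c_0$ so that Proposition 8, with $N=C_0n$, gives total variation at most 0.01. The amplified test then rejects the mixture with probability at most 0.02.

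By Lemma 10, $\|\rho_\theta-\sigma\|_1\ge c\Theta$ with probability at least 1/8. If $\varepsilon\le c\Theta$, the amplified test would reject the mixture with probability at least $0.99/8$, a contradiction.

So $\varepsilon_{\rm ad}(n)\gtrsim\Theta$. With (21) and Lemma 5, this gives $\varepsilon_{\rm ad}(n)\gtrsim\Psi_n$. Together with Section 4, Theorem 2 is proved. ∎

## 6. Proofs of the corollaries

**Corollary 3.** For large n we have $I_n=r$, which gives the collective rate.

For large n, every minimum in $\Psi_n$ is attained by its second entry. The $R_b$ grow geometrically and $R_{\bar a}\asymp r$, so

$$\Psi_n\asymp r^{1/4}n^{-1/2}\sum_a\sqrt{M_aR_a}.$$

Cauchy–Schwarz on each block $2R_{a-1}\le i<2R_a$ gives $\operatorname{tr}\sqrt\sigma\lesssim\sum_a\sqrt{M_aR_a}$. Conversely,

$$\sum_a\sqrt{M_aR_a}\lesssim\sum_k\sqrt{2^kP_{2^k}}\le\sum_k\sum_{l\ge k}2^{(k+l)/2}\sqrt{p_{2^l}}\lesssim\sum_l2^l\sqrt{p_{2^l}}\lesssim\operatorname{tr}\sqrt\sigma.$$

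By Lemma 5, small ε forces large n. Inverting the rates finishes the proof. ∎

**Corollary 4.** Put $\alpha=\beta-1$. Then $P_i\lesssim i^{-\alpha}$ for all i, and $P_i\asymp i^{-\alpha}$ for $i\le d/2$. For small δ and large d, we have $I(\delta)\asymp\delta^{-1/\alpha}$ and $Z_I\asymp\sum_{i\le I}i^{(1-2\beta)/3}$. Theorem 1 gives the collective rates.

For the single-copy rates, $M_a\lesssim R_a^{-\alpha}$ at all levels. For large d, the levels with $R_a\le n^2$ also satisfy $M_a\asymp R_a^{-\alpha}$ and $R_{a+1}\asymp R_a$, and $R_0\asymp1$.

*Case $\alpha\ne1/2$.* Put $R_*=n^{1/(\alpha+3/2)}$, and bound every $x_b$ by 1. The inner sums are geometric. The term a of $\Psi_n$ is at most a constant times

$$R_a^{-\alpha/2}(R_a/n)^{\alpha/(2\alpha+1)}\quad\text{if }R_a\le R_*,\qquad\qquad R_a^{-\alpha}\quad\text{if }R_a>R_*.$$

For $\alpha>1/2$, the sum is dominated by $a=0$ and has order $n^{-\alpha/(2\alpha+1)}$. For $\alpha<1/2$, it is dominated by $R_a\asymp R_*$ and has order $n^{-\alpha/(\alpha+3/2)}$. In each case a single pair $(a,b)$ with $x_b=1$ attains this order.

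*Case $\alpha=1/2$.* Let $L=\log(2n)$. For $x_b>0$, put $z_{ab}=\sqrt{x_bR_aR_b/n}$. Then

$$M_a\min\{M_b,\,x_bR_a\sqrt{R_b}/n\}\lesssim\sqrt{x_b/n}\,\min\{z_{ab},1/z_{ab}\},$$

and the two sides have the same order when $R_b\le n^2$. Use subadditivity of the square root and sum over a first:

$$\Psi_n\lesssim\max_x\sum_b\min\{(x_b/n)^{1/4},R_b^{-1/4}\}\lesssim L^{7/8}n^{-1/4}.$$

The last step applies Hölder's inequality to the $O(L)$ levels with $R_b\le n$, and sums a geometric series over the rest.

For the matching lower bound, take $x_b\asymp L^{-1/2}$ on the levels with $R_b\le n^2$. There are order L levels a with $R_a\le\sqrt n$. Each has some $b\ge a$ with $z_{ab}\asymp1$, and so contributes at least a constant times $L^{-1/8}n^{-1/4}$. Hence $\Psi_n\asymp L^{7/8}n^{-1/4}$.

Inverting these rates gives the stated complexities. ∎
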